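# Prime Integral Points on Anisotropic Principal Homogeneous Spaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $D$ be a central division algebra over $\mathbb Q$ of degree $n$ which splits over $\mathbb R$. For $n$ larger than an absolute constant, we prove an asymptotic formula for the number of elements of given reduced norm whose $n^2$ coordinates, in an arbitrary basis, are all prime. If there is no local obstruction these points are Zariski dense, and the saturation number is exactly $n^2$. The main tools are an average over Hecke neighbours and a sharp mean value theorem for the exponential sum over the integral points. We also use a spectral gap from automorphic forms and the recent zero-free half-plane for Dirichlet $L$-functions.

## Section 1.

### 1.A: Prime points of a given reduced norm.

Let $D$ be a central division algebra over $\mathbb Q$ of degree $n$ with $D_{\mathbb R}\cong \mathrm{Mat}_n(\mathbb R)$, and put $d=n^2$. Choose any basis $e_1,\dots,e_d$ of $D$, write $x=\sum x_je_j$, and let $D(\mathbb Z)=\bigoplus\mathbb Ze_j$. For $m\neq0$ the variety
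$$V_m=\{x:\operatorname{Nrd}x=m\}$$
is a principal homogeneous space for the anisotropic group $SL_1(D)$. We assume that $V_m(\mathbb Z)$ is nonempty. For any norm $\|\ \|$ on $D_{\mathbb R}$, the number $N(T)$ of $x\in V_m(\mathbb Z)$ with $\|x\|\le T$ has order $T^{d-n}$. Call $x$ a *prime point* if every $|x_j|$ is prime, and let $\pi(T)$ count the prime points with $\|x\|\le T$.

The saturation number $r_0$ of $f=x_1\cdots x_d$ is the least $r$ for which the points where $f$ has at most $r$ prime factors are Zariski dense in $V_m$. The local to global conjecture of Bourgain, Gamburd and Sarnak [B-G-S] predicts that $r_0=n^2$ when $f$ is weakly primitive, that is, when its values on $V_m(\mathbb Z)$ have no common factor.

For the split algebra $\mathrm{Mat}_n$, $n\ge3$, in its standard basis, Nevo and Sarnak proved this by using the linearity of the determinant in each row. They also conjectured an asymptotic formula [N-S, Theorem 1.4 and (1.4)]. Horesh and Nevo [H-N] carried that approach to other varieties. A division algebra has no unipotent elements, and [N-S] singles it out as a case in which only the affine sieve was known to apply. For prime $n$ the sieve gives $r_0\ll n^2\log n$ [N-S, Theorem 6.3].

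We settle this case for all large $n$. Let $\mu_p$ be the invariant measure on $V_m(\mathbb Q_p)$, restricted to $V_m(\mathbb Z_p)$ and scaled to have mass one. Set
$$\mathfrak S=\prod_p\Big(1-\frac1p\Big)^{-d}\mu_p\{x:\ p\nmid x_1\cdots x_d\}.\tag{1.1}$$

**Theorem 1.1.** *There is an absolute constant $n_0$ with the following property. If $n\ge n_0$, then for every $D$, every basis, every $m$ and every norm, the product (1.1) converges absolutely and there is $\delta>0$ such that*
$$\sum_{x\in V_m(\mathbb Z),\ \|x\|\le T}\Lambda(|x_1|)\cdots\Lambda(|x_d|)=\mathfrak S\,N(T)+O(T^{d-n-\delta}).$$
*Moreover*
$$\pi(T)=\Big(\mathfrak S+O\Big(\frac{\log\log T}{\log T}\Big)\Big)\frac{N(T)}{(\log T)^{n^2}}.$$

**Corollary 1.2.** *For $n\ge n_0$, the prime points are Zariski dense in $V_m$ if and only if $f$ is weakly primitive on $V_m(\mathbb Z)$. In that case $r_0=n^2$.*

**Remarks 1.3.**

1) Every $D$ provides examples without local obstruction. For instance, take $m=1$ and a basis with $e_1+\dots+e_d=1$.

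2) The theorem solves in primes an equation of degree $n$ in $n^2$ variables. The general results on prime solutions ([C-M], [D-Y]) require the singular locus to have codimension at least exponential in the degree. For the reduced norm this codimension is $4$.

3) We have not computed $n_0$, and the method says nothing about small degrees.

4) Theorem 1.1 uses the theorem that no Dirichlet $L$-function vanishes in $\operatorname{Re}s>7/8$ ([OAI]; see also [Li]). It enters only through Lemma 5.2. Theorems 1.4 and 1.5 below do not depend on it.

### 1.B: Sums with arbitrary coefficients.

Theorem 1.1 comes from an inequality for arbitrary functions of the coordinates. Let $g:\mathbb Z\to\mathbb C$ be supported in $[-T,T]$. Write $\Delta_hg(x)=g(x)\overline{g(x+h)}$, $e(t)=e^{2\pi it}$, and
$$\|g\|_{U^3}^8=(3T)^{-4}\sum_{x,h_1,h_2,h_3}\Delta_{h_1}\Delta_{h_2}\Delta_{h_3}g(x),\qquad \|g\|_W=\int_0^1|\hat g(\theta)|\,d\theta .$$

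**Theorem 1.4.** *Let $0<\vartheta\le1/20$ and $n\ge n_1(\vartheta)$. If $f_1,\dots,f_d$ are bounded by $1$ and supported in $[-T,T]$, then*
$$\Big|\sum_{x\in V_m(\mathbb Z)}\prod_{j=1}^df_j(x_j)\Big|\ll T^{d-n}\prod_{j=1}^d\big(\|f_j\|_{U^3}+T^{-1}\big)^{1/1000}\,\|f_j\|_W^{\vartheta}.$$
*The implied constant does not depend on $T$ or the $f_j$.*

The exponent $1/1000$ is independent of $n$, so the savings from different coordinates multiply. That $\vartheta$ can be taken small is a consequence of the following mean value theorem.

Let $\mathcal O$ be a maximal order and $\mathcal O^\vee$ its dual for the reduced trace. Give $\mathbb T=D_{\mathbb R}/\mathcal O^\vee$ its Haar probability measure. For $w\in C_c^\infty(D_{\mathbb R})$ put
$$S(\theta)=\sum_{x\in\mathcal O,\ \operatorname{Nrd}x=m}w(x/T)\,e(\operatorname{Trd}\theta x).$$

**Theorem 1.5.** *If $r>2$ and $n\ge n_2(r)$, then $\displaystyle\int_{\mathbb T}|S(\theta)|^r\,d\theta\ll T^{(d-n)r-d}$.*

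For $w\ge0$ with $w(0)>0$, a neighbourhood of $\theta=0$ already contributes this much.

**Remarks 1.6.**

(i) The closest earlier argument is that of Green and Peluse [G-P] for sums of four squares of primes. They average over rational rotations, apply Cauchy–Schwarz, and bound the result by a $U^3$ norm. Sections 2 and 4 have the same outline. In [G-P] the rotations exist only on a sparse set of solutions, and Cauchy–Schwarz costs a power of a logarithm. Here Hecke neighbours exist at every point, which leads to an asymptotic formula, but Cauchy–Schwarz costs $T^{n/2}$. Theorem 1.5 and the multiplication of savings overcome this loss.

(ii) The use of mean value theorems such as Theorem 1.5 follows Bourgain [Bo] and Green [Gr]. A circle method inside division algebras is developed, for a different problem, in [A+].

(iii) We also need a power saving for the $U^3$ norm of the primes. It is proved in Section 5 by the derivative method of Gowers [Go] and the degree lowering of Peluse and Prendiville [P-P].

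Throughout, $n$ and $T$ are large. Implied constants may depend on $D$, $\mathcal O$, the basis, $m$, the norm, $w$, $r$, $\vartheta$ and $\varepsilon$.

## Section 2. The Hecke Average

Let $|\ |$ be the operator norm on $D_{\mathbb R}=\mathrm{Mat}_n(\mathbb R)$. Put $G=SL_n(\mathbb R)$, $\Gamma=\mathcal O\cap G$ and $V=\{x\in\mathcal O:\operatorname{Nrd}x=m\}$. We use the following standard facts ([Re], [P-R]).

- By Eichler's theorem, every nonzero one-sided ideal of $\mathcal O$ has a generator $c$ of positive norm. Its index is $(\operatorname{Nrd}c)^n$.
- $\Gamma$ is cocompact in $G$. So $c$ can be chosen *balanced*, meaning that $|c^{\pm1}|\ll(\operatorname{Nrd}c)^{\pm1/n}$.
- $V$ is a finite union of orbits $\Gamma z$, and it has $O(T^{d-n})$ points with $|x|\le T$.

Let $H$ be large with $H^2\le T$. Choose a prime $p\in[H^n,2H^n]$ with $p\nmid m$ and $\mathcal O/p\mathcal O\cong\mathrm{Mat}_n(\mathbb F_p)$. There are
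$$M=\frac{p^n-1}{p-1}\asymp H^{d-n}$$
left ideals of reduced norm $p$, and equally many right ideals. Let $\mathcal A$ and $\mathcal B$ be sets of balanced generators for the left and right ideals respectively. For a finitely supported function $F$ on $\mathcal O$ define
$$\mathcal TF(y)=\frac1M\sum_{\substack{a\in\mathcal A,\ b\in\mathcal B\\ by\in\mathcal Oa}}F(bya^{-1}),\qquad y\in\mathcal O .$$
Write $\hat F(\theta)=\sum_y F(y)e(-\operatorname{Trd}\theta y)$ and $\|F\|_W=\int_{\mathbb T}|\hat F|$. If $F$ is supported in $|x|\ll T$ then so is $\mathcal TF$, uniformly in $H$.

**Lemma 2.1.** *We have $\sum_{x\in V}F(x)=\sum_{y\in V}\mathcal TF(y)$ and $\|\mathcal TF\|_W\le M\|F\|_W$.*

*Proof.* An element of $\mathcal O$ of norm $mp$ has rank $n-1$ modulo $p$. So it lies in exactly one $\mathcal Oa$ and exactly one $b\mathcal O$. Thus $xa=by$ defines a bijection between $V\times\mathcal A$ and $\mathcal B\times V$, which gives the first claim.

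For the second, the condition $by\in\mathcal Oa$ defines a subgroup of finite index, and its indicator function is an average of characters. By Fourier inversion, each of the $M^2$ terms of $M\,\mathcal TF$ is therefore a superposition of characters of $y$ with total mass at most $\|F\|_W$. ∎

For $a,a'\in\mathcal A$ and $b,b'\in\mathcal B$, let $Y=\{y\in\mathcal O: by\in\mathcal Oa,\ b'y\in\mathcal Oa'\}$ and
$$C(a,b,a',b')=\sum_{y\in Y}F(x)\overline{F(x')},\qquad x=bya^{-1},\quad x'=b'ya'^{-1}.$$
Let $c$ be a balanced generator of $\mathcal Oa\cap\mathcal Oa'$. Its norm is $p$ or $p^2$. Put $u=ca^{-1}$ and $u'=ca'^{-1}$. These lie in $\mathcal O$, have size $O(H)$, and depend only on $a,a'$. We have $\mathcal Oc\subset Y$, and for $h\in\mathcal O$ the shift $y\mapsto y+hc$ acts by
$$x\mapsto x+bhu,\qquad x'\mapsto x'+b'hu'.\tag{2.1}$$

**Lemma 2.2.** *Let $F\ll1$ be supported in $|x|\ll T$. Suppose that for each $(a,a',b')$ we have $|C(a,b,a',b')|\le\kappa T^d$ for all but at most $E$ values of $b$. Then*
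$$\sum_{y\in\mathcal O}|\mathcal TF(y)|^2\ll T^d\Big(M^2\kappa+\frac EM\Big).$$

*Proof.* The left side equals $M^{-2}\sum C(a,b,a',b')$, so only the exceptional quadruples need attention. The lattice $\mathcal Oc$ has a basis of size $O(H^2)$, and hence $C\ll T^d/[\mathcal O:Y]$.

Modulo $p$, the ideal $\mathcal Oa$ consists of the matrices that kill a certain line. The condition $by\in\mathcal Oa$ says that $y$ maps this line into the line $\ker b$. So $[\mathcal O:Y]=p^{2(n-1)}\asymp M^2$ if $a\ne a'$, and $[\mathcal O:Y]\gg M$ if $a=a'$. For each $b'$ the exceptional terms therefore total $O(ET^d)$. ∎

## Section 3. The Mean Value Theorem

### 3.1 Spectral estimates

Normalize Haar measure so that $\operatorname{vol}(G/\Gamma)=1$.

**Lemma 3.1.** *Let $\phi$ be a function on $G$ which is bounded by $1$ and supported in $|g|\ll T$. For every congruence subgroup $\Gamma'\subset\Gamma$, convolution by $\phi$ has norm $O(T^{8(d-n)/9})$ on $L^2_0(G/\Gamma')$, uniformly in $\Gamma'$.*

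*Proof.* Every irreducible constituent of $L^2_0(G/\Gamma')$ occurs in the restriction to $G$ of $\pi_\infty$, for some automorphic representation $\pi$ of $D^\times(\mathbb A)$ which is not a character. By the Jacquet–Langlands correspondence [Ba], $\pi_\infty$ is the real component of a discrete automorphic representation of $GL_n$. By [M-W] the latter is the Speh representation of length $k$ attached to a cuspidal representation of $GL_l$, where $kl=n$ and $l\ge2$.

The real part of the Langlands parameter of $\pi_\infty$ thus has entries
$$\tfrac{k+1}2-i+\epsilon_t\qquad(1\le i\le k,\ 1\le t\le l),$$
where $\sum\epsilon_t=0$, and $|\epsilon_t|<\frac12$ by [J-S]. The sum of the $j$ largest entries is at most
$$\frac{j(n-j)}{2l}+\frac{\min(j,n-j)}2\le\Big(\frac12+\frac2n\Big)\frac{j(n-j)}2 .$$
The corresponding sum for $\rho$ is $j(n-j)/2$. For $n>8$ the parameter is therefore strictly dominated by $\frac34\rho$, and the $K$-finite matrix coefficients lie in $L^8(G)$ [Kn, Theorem 8.48].

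It follows that fourth tensor powers are tempered [C-H-H]. The transfer principle of [Ne] and the Kunze–Stein inequality, used as in the proof of [N-S, Theorem 3.3], now bound the norm by $O(\operatorname{vol}\{|g|\ll T\}^{7/8+\varepsilon})$. This volume is $O(T^{d-n})$. ∎

### 3.2 Major and minor arcs

In this section $H=T^{1/400}$ and $P=H^4$. Let $\mathfrak M$ be the set of $\theta\in\mathbb T$ for which
$$|u\theta v-\lambda|\le P/T$$
for some $\lambda\in\mathcal O^\vee$ and some nonzero $u,v\in\mathcal O$ with $|u|,|v|\le P$. Each map $\theta\mapsto u\theta v$ preserves the measure on $\mathbb T$, so
$$\operatorname{meas}\mathfrak M\ll P^{3d}T^{-d}.\tag{3.1}$$

**Lemma 3.2.** *If $\theta\notin\mathfrak M$ then $S(\theta)\ll T^{d-n}H^{-d/4}$.*

*Proof.* Take $F(x)=w(x/T)e(\operatorname{Trd}\theta x)$, and split $C(a,b,a',b')$ into $O(H^{2d})$ sums over cosets of $\mathcal Oc$. By (2.1), each is a sum over $h\in\mathcal O$ of a linear phase times a smooth weight. The frequency is $u\theta b-u'\theta b'$, and the $k$-th derivatives of the weight are $O((H^2/T)^k)$. By Poisson summation, $C\ll_k T^dH^{-k}$ for every $k$, unless the frequency is within $H^3/T$ of $\mathcal O^\vee$.

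Fix $a,a',b'$. If the exception occurred for two values $b_1\ne b_2$, then $u\theta(b_1-b_2)$ would be within $2H^3/T$ of $\mathcal O^\vee$, and $\theta$ would lie in $\mathfrak M$. So Lemma 2.2 applies with $E=1$. By Lemma 2.1 and Cauchy–Schwarz,
$$S(\theta)\ll T^{(d-n)/2}(T^d/M)^{1/2}\ll T^{d-n}\,T^{n/2}H^{-(d-n)/2}.$$
This gives the claim for $n\ge1000$. ∎

On $\mathfrak M$ we treat each orbit $\Gamma z\subset V$ separately, and write $S_z$ for its contribution to $S$. For $\xi\in D$, let $\sigma(\xi)$ be the mean of $e(\operatorname{Trd}\xi\gamma z)$ over $\gamma\in\Gamma$. This makes sense because the function factors through a finite quotient of $\Gamma$. For $\beta\in D_{\mathbb R}$ put
$$I(\beta)=\int_Gw(gz/T)\,e(\operatorname{Trd}\beta gz)\,dg .$$

**Lemma 3.3.** *Let $\theta\in\mathfrak M$, and write $\theta=\xi+\beta$ with $\xi=u^{-1}\lambda v^{-1}$. Then*
$$S_z(\theta)=\sigma(\xi)I(\beta)+O(P^{4d}T^{8(d-n)/9}).$$

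*Proof.* Let $\Gamma'=\{\gamma\in\Gamma:\xi\gamma\equiv\xi\bmod\mathcal O^\vee\}$. This is a congruence subgroup, and its index is at most
$$[\mathcal O:\{y:\xi y\in\mathcal O^\vee\}]\le|\operatorname{Nrd}uv|^n\le P^{2d}.$$
The factor $e(\operatorname{Trd}\xi\gamma z)$ is constant on each coset $\Gamma'\gamma_0$. So with $F(x)=w(x/T)e(\operatorname{Trd}\beta x)$, it suffices to prove
$$\sum_{\gamma\in\Gamma'\gamma_0}F(\gamma z)=\frac{I(\beta)}{[\Gamma:\Gamma']}+O(P^{2d}T^{8(d-n)/9}).\tag{3.2}$$

Let $s_1\ge\dots\ge s_n$ be the singular values of $T\beta$, and put $\epsilon_i=\min(1,s_i^{-1})$. Since $|\operatorname{Nrd}u|\ge1$, we have $|\wedge^ku^{-1}|\le P^{n-k}$, and likewise for $v$. Also $|u(T\beta)v|\le P$. Hence
$$\prod_i\epsilon_i^{-1}=\max_k|\wedge^k(T\beta)|\le P^{2n}.$$

After orthogonal changes of $x$ on the two sides, the phase is $T^{-1}\sum s_ix_{ii}$. Consider the following two bases of $\mathfrak{sl}_n$:

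- acting on the left, $\epsilon_iE_{ij}$ for $j\ne i$, and $\epsilon_i(E_{ii}-E_{nn})$ for $i<n$;
- acting on the right, the transposes of these.

Each of these vector fields sends the phase to a linear form in $x/T$ with bounded coefficients. So all derivatives of $F$ of bounded order along them are $O(1)$. Multiply the vector fields by a small constant. Then apply
$$\varphi(0)=\int_0^1\varphi(t)\,dt-\int_0^1(1-t)\varphi'(t)\,dt$$
along each of the corresponding one-parameter subgroups in turn. This expresses $F(gz)$ exactly as a sum of $O(1)$ terms
$$\iint\phi(kgk')\,\psi(k)\,\psi'(k')\,dk\,dk'.$$
Here $\phi\ll1$ is supported in $|g|\ll T$. The functions $\psi,\psi'$ are supported in a small fixed neighbourhood of the identity. They have $L^1$ norm $O(1)$ and supremum $O(\prod\epsilon_i^{-n})$, so their $L^2$ norms are $O(P^d)$.

Sum such a term over $g\in\Gamma'\gamma_0$. The result is a matrix coefficient of convolution by $\phi$ on $L^2(G/\Gamma')$. The two vectors are the periodizations of $\psi(g)$ and $\psi'(\gamma_0^{-1}g^{-1})$, and they have norm $O(P^d)$. The constant functions contribute $\int\phi\int\psi\int\psi'/[\Gamma:\Gamma']$, and these contributions add up to the main term of (3.2). Lemma 3.1 bounds the rest. ∎

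### 3.3 The local factors

**Lemma 3.4.** *If $\xi$ has order $q$ in $D/\mathcal O^\vee$, then $\sigma(\xi)\ll q^{1-n/2}$. The sum of $|\sigma(\xi)|^2$ over all $\xi$ of order $q$ is $O(q)$.*

*Proof.* By strong approximation, the image $\Gamma_q$ of $\Gamma$ in $\mathcal O/q\mathcal O$ has $\gg q^{d-1}$ elements. The map $\gamma\mapsto\gamma z$ is $O(1)$-to-one modulo $q$. So the second claim follows from Parseval's identity.

For the first claim, write $\sigma(\xi)$ as the mean of $e(\operatorname{Trd}z\xi\gamma_1\gamma_2)$ over $\gamma_1,\gamma_2\in\Gamma_q$. Apply Cauchy–Schwarz, and extend the range of $\gamma_2$ to all of $\mathcal O/q\mathcal O$ at the cost of a factor $O(q)$. With $\mathfrak a=\{y\in\mathcal O:z\xi y\in\mathcal O^\vee\}$, this gives
$$|\sigma(\xi)|^2\ll q\operatorname{Prob}(\gamma_1-\gamma_1'\in\mathfrak a)\ll q^2/[\mathcal O:\mathfrak a].$$
The right ideal $\mathfrak a=c\mathcal O$ contains $\operatorname{Nrd}c$. Hence $q$ divides $m\operatorname{Nrd}c$, and $[\mathcal O:\mathfrak a]=(\operatorname{Nrd}c)^n\gg q^n$. ∎

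Up to a constant factor, $I(\beta)=T^{d-n}\hat\nu(T\beta)$. Here $\nu=w(x)\,\delta(\det x-m/T^n)\,dx$ and $\hat\nu(\zeta)=\int e(\operatorname{Trd}\zeta x)\,d\nu$.

**Lemma 3.5.** *Uniformly in $T$, for $B\ge1$,*
$$\hat\nu(\zeta)\ll B^{-(n-2)/6}\quad\text{if }|\zeta|=B,\qquad\qquad\int_{|\zeta|\le B}|\hat\nu(\zeta)|^2d\zeta\ll B^2 .$$

*Proof.* Let $\bar x$ consist of the first $n-1$ rows of $x$, and let $\omega(\bar x)$ be the volume that they span. This volume is a product of distances to subspaces of codimension at least $2$. So $\omega^{-s}$ is locally integrable for every $s<2$. The projection of $|\nu|$ to $\bar x$ has density $O(1/\omega)$. By Hölder's inequality,
$$|\nu|\{\bar x\in\Omega\}\ll(\operatorname{meas}\Omega)^{1/3}.\tag{3.3}$$

For the first bound we may take $\zeta$ diagonal with $\zeta_{11}=B$. Adding $t$ times row $j$ to row $1$ preserves $\delta(\det x-m/T^n)\,dx$, fixes the other rows, and changes the phase by $tBx_{j1}$. Repeated integration by parts along these flows disposes of the region where $|x_{j1}|>B^{-1/2}$ for some $2\le j\le n-1$. By (3.3), the remaining region has mass $O(B^{-(n-2)/6})$.

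For the second bound, the part of $\nu$ on which $\omega<B^{-2d}$ has mass $O(B^{-d})$ and is negligible. Split the rest into $n$ parts, according to which entry of the last row has the largest cofactor. Each part is carried by a graph over the other $d-1$ entries, with density $O(1/\omega)$. The square of the $L^2$ norm of this density is
$$\ll B\int\omega^{-2+1/(2d)}\,d\bar x\ll B.$$
Apply Plancherel's theorem in these $d-1$ variables, and integrate trivially over the remaining frequency. ∎

*Proof of Theorem 1.5.* By Lemma 3.2 and Parseval's identity,
$$\int_{\mathbb T\setminus\mathfrak M}|S|^r\ll (T^{d-n}H^{-d/4})^{r-2}\,T^{d-n}=T^{(d-n)r-d}\cdot T^nH^{-(r-2)d/4}.$$
The last factor is at most $1$ when $n\ge1600/(r-2)$.

By (3.1), the error term of Lemma 3.3 contributes $O(T^{(d-n)r-d})$ to the integral over $\mathfrak M$, because $P^{11d/2}\le T^{(d-n)/9}$. The main term contributes at most
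$$\sum_{\xi\in D/\mathcal O^\vee}|\sigma(\xi)|^r\int_{D_{\mathbb R}}|I(\beta)|^rd\beta\ll T^{(d-n)r-d}\sum_{q\ge1}q^{1-(r-2)(n/2-1)}\sum_{B=1,2,4,\dots}B^{2-(r-2)(n-2)/6},$$
by Lemmas 3.4 and 3.5. Both series converge when $n$ is large in terms of $r$. ∎

## Section 4. Multilinear Sums

In this section we prove Theorem 1.4. After multiplying the basis by an integer and rescaling $m$, we may assume that $D(\mathbb Z)\subset\mathcal O$. Choose an integer $K$ with $K\mathcal O\subset D(\mathbb Z)$. The forms $\ell_j(x)=Kx_j$ are then integral on $\mathcal O$.

Replace $f_j$ by the function which equals $f_j(t)$ at $Kt$ and vanishes off $K\mathbb Z$. This changes $T$ and the norms by bounded factors only. The sum to be estimated becomes $\sum_{x\in V}F(x)$, where
$$F(x)=\prod_jf_j(\ell_j(x)),\qquad \|F\|_W\le\prod_j\|f_j\|_W .$$

Put $\delta_j=\min(1,\|f_j\|_{U^3}+T^{-1})$ and $s=\lfloor d/10\rfloor$. Let $J$ be a set of $s$ indices with the smallest $\delta_j$, and let $U=\prod_{j\in J}\delta_j$. Then
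$$T^{-s}\le U\le\prod_{j=1}^d\delta_j^{1/11}.\tag{4.1}$$
We use Section 2 with $H=H_0U^{-1/(4d)}$, where $H_0$ is a large constant. Note that $H\ll T^{1/40}$.

### 4.1 Transversality

Split $\{1,\dots,d\}$ into two sets $J_1,J_2$ of size at most $\lceil d/2\rceil$. Given $(a,b,a',b')$, consider the following families of linear forms in $h$:
$$\mathcal F=\{\ell_j(bhu)\}_{j\in J},\qquad \mathcal G_0=\{\ell_j(bhu)\}_{j\notin J},\qquad\mathcal G_i=\{\ell_j(b'hu')\}_{j\in J_i}\quad(i=1,2).$$
Call the quadruple *transverse* if $\mathcal F\cup\mathcal G_i$ is linearly independent for each $i=0,1,2$.

**Lemma 4.1.** *For fixed $(a,a',b')$, the quadruple is transverse for all but $O(H^{s+\lceil d/2\rceil})$ values of $b$.*

*Proof.* The condition for $i=0$ always holds. Write $\ell_j(x)=\operatorname{Trd}(e_j^*x)$ with $e^*_j\in D$. If the condition fails for $i=1$ or $2$, then $u\alpha b=u'\alpha'b'$ for some nonzero elements
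$$\alpha\in\operatorname{span}_{\mathbb Q}\{e_j^*\}_{j\in J},\qquad\alpha'\in\operatorname{span}_{\mathbb Q}\{e_j^*\}_{j\in J_i}.$$
Since $D$ is a division algebra, $b=\alpha^{-1}u^{-1}u'\alpha'b'$. So $b$ lies in the image of a rational map in at most $s+\lceil d/2\rceil$ variables. The closure of this image has at most that dimension, and its degree is bounded in terms of $n$. Such a variety contains $O(H^{s+\lceil d/2\rceil})$ points of $\mathcal O$ of size $O(H)$. ∎

### 4.2 The transverse correlations

**Lemma 4.2.** *For a transverse quadruple, $C(a,b,a',b')\ll T^dH^dU$.*

*Proof.* Let $k_i=|\mathcal G_i|$. Let $\mathcal H_i$ be the set of $h\in\mathcal O$ with $|h|\le T/H^2$ at which all the forms in $\mathcal G_i$ vanish. On this ball each form takes $O(T)$ values. So the pigeonhole principle gives $|\mathcal H_i|\gg T^{d-k_i}H^{-2d}$.

By transversality, each fibre of $\mathcal F:\mathcal H_i\to\mathbb Z^J$ has $O(T^{d-k_i-s})$ points. Let $\nu_i$ be the distribution of $\mathcal F(h)-\mathcal F(h')$, for independent uniform $h,h'\in\mathcal H_i$. Then $\nu_i$ is positive definite, and
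$$\nu_i(t)\ll H^{2d}T^{-s}\qquad(t\in\mathbb Z^J).\tag{4.2}$$

Write the summand of $C$ as $F_J\,g_0g_1g_2$. Here $F_J=\bigotimes_{j\in J}f_j$ is evaluated at $(\ell_j(x))_{j\in J}$, the factor $g_0$ collects the remaining factors of $F(x)$, and $g_1g_2=\overline{F(x')}$ is split according to $J_1,J_2$. By (2.1), $g_i$ is unchanged by the shift $y\mapsto y+hc$ for $h\in\mathcal H_i$.

Replace $y$ by $y+(h_0+h_1+h_2)c$, and average over $h_i\in\mathcal H_i$. Only values $|y|\ll T$ contribute. For each $y$, three applications of Cauchy–Schwarz remove $g_0$, $g_1$ and $g_2$ (see [G-T1, Appendix B]). Now apply Hölder's inequality in $y$. Each value of $(\ell_j(x))_{j\in J}$ arises from $O(T^{d-s})$ values of $y$, so
$$|C|^8\ll T^{8d-s}\sum_{t_0,t_1,t_2}\nu_0(t_0)\nu_1(t_1)\nu_2(t_2)\sum_{t\in\mathbb Z^J}\Delta_{t_0}\Delta_{t_1}\Delta_{t_2}F_J(t).$$

Since $\nu_2$ is positive definite, the sum over $t_2$ and $t$ is nonnegative for each $t_0,t_1$. We may therefore replace $\nu_0$ and $\nu_1$ by the constant in (4.2). After this, the sum over $t_0,t_1,t$ is nonnegative for each $t_2$, and we may replace $\nu_2$ as well. The resulting sum factors over $j\in J$:
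$$|C|^8\ll T^{8d-s}(H^{2d}T^{-s})^3\prod_{j\in J}T^4\|f_j\|_{U^3}^8\le T^{8d}H^{6d}U^8.\qquad∎$$

### 4.3 Proof of Theorem 1.4

Lemmas 2.2, 4.1 and 4.2 give
$$\sum_y|\mathcal TF(y)|^2\ll T^d\big(H^{3d}U+H^{-d/4}\big)\ll T^dU^{1/16}.$$
Lemma 2.1 gives $\|\mathcal TF\|_W\ll U^{-1/4}\|F\|_W$.

Fix $w$ so that $w(y/T)=1$ on the support of $\mathcal TF$, and put $r=2/(1-\vartheta)$. By Lemma 2.1, Hölder's inequality and Theorem 1.5,
$$\Big|\sum_{x\in V}F(x)\Big|=\Big|\int_{\mathbb T}\widehat{\mathcal TF}\cdot S\Big|\le\|\mathcal TF\|_W^{\vartheta}\,\|\mathcal TF\|_2^{1-\vartheta}\,\|S\|_r\ll T^{d-n}\,U^{\frac{1-\vartheta}{32}-\frac\vartheta4}\,\|F\|_W^\vartheta .$$
The exponent of $U$ is at least $1/64$. The theorem now follows from (4.1). ∎

## Section 5. Uniformity of the Primes

This section does not involve $D$, and its notation is independent of the rest of the paper. We write $\|t\|$ for the distance from $t$ to $\mathbb Z$, and $c_q$ for Ramanujan's sum. We use Heath-Brown's approximation
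$$\Lambda_R(x)=\sum_{q\le R}\frac{\mu(q)}{\varphi(q)}c_q(x)=\sum_{k\mid x,\ k\le R}\lambda_k,\qquad\lambda_k\ll R^\varepsilon .$$
Let $1\le R\le T^{1/50}$, let $I\subset[1,T]$ be an interval, and put $f=(\Lambda-\Lambda_R)1_I$.

**Proposition 5.1.** *There is an absolute constant $0<c_0\le1$ such that $\|f\|_{U^3}\ll T^\varepsilon R^{-c_0}$.*

### 5.1 Exponential sums

**Lemma 5.2.** $\|\hat f\|_\infty\ll T^{1+\varepsilon}R^{-1/2}$.

*Proof.* Given $\theta$, choose a reduced fraction with $|\theta-a/q|\le R/(qT)$ and $q\le T/R$. Expand $\Lambda_R$ into characters $e(-bx/k)$ with $k\le R$. At most one fraction $b/k$ lies within $1/(2R^2)$ of $\theta$. The others contribute $O(R^3)$ to $\sum_I\Lambda_R(x)e(\theta x)$.

Suppose $q\le R$. The exceptional fraction is then $a/q$, and it contributes $\frac{\mu(q)}{\varphi(q)}\sum_Ie((\theta-a/q)x)$. The zero-free half-plane [OAI] gives
$$\sum_{x\le X}\Lambda(x)\chi(x)=1_{\chi=\chi_0}X+O(X^{7/8}\log^2qX).$$
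By partial summation, $\sum_I\Lambda(x)e(\theta x)$ has the same main term, with error $O(RT^{7/8+\varepsilon})$.

Suppose $q>R$. Then $\|\theta-b/k\|\ge1/(2qk)$, so the exceptional fraction contributes $O(T^{1+\varepsilon}/R)$. Vinogradov's estimate [I-K, Theorem 13.6] bounds the sum with $\Lambda$ by $O(T^{1+\varepsilon}R^{-1/2})$. ∎

### 5.2 Proof of Proposition 5.1

Put $\eta=T^{-\varepsilon}\min(1,\|f\|_{U^3})$. We may assume $\eta\ge T^{-c_1}$ for a small absolute constant $c_1$, since otherwise there is nothing to prove.

Write $X\lesssim Y$ if $|X|\le\eta^{-C}Y$ for some absolute $C$. We say *many* to mean a proportion $\gtrsim1$. Powers of $\log T$ and divisor functions are $\lesssim1$. We shall show that $\|\hat f\|_\infty\gtrsim T$. Together with Lemma 5.2, this proves the proposition.

We use three standard facts.

**(A)** Let $g,g_1,\dots,g_K$ be vectors of norm at most $1$ with $|\langle g,g_i\rangle|\ge\kappa$ for all $i$. Then $|\langle g_i,g_{i'}\rangle|\ge\kappa^2/2$ for at least $\kappa^2K^2/2$ pairs. This follows from Cauchy–Schwarz.

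**(B)** Let $g\lesssim1$ be supported on an interval of length $O(Y)$. Then the set where $|\hat g|\gtrsim Y$ is covered by $\lesssim1$ arcs of length $1/Y$. This follows from the large sieve.

**(C)** Suppose $\|k\alpha\|\le\epsilon$ for many $|k|\le L$, where $\epsilon$ and $1/L$ are smaller than a suitable fixed power of $\eta$. Then $\|q\alpha\|\lesssim\epsilon/L$ for some $1\le q\lesssim1$. This is Vinogradov's lemma [G-T2, Lemma 3.2].

*Step 1: reduction to a bilinear sum.* By the definition of the $U^3$ norm, there is a set $\mathcal H$ of many $|h|\le T$, with frequencies $\theta_h$, such that
$$\Big|\sum_xf(x)\overline{f(x+h)}e(\theta_hx)\Big|\gtrsim T\qquad(h\in\mathcal H).\tag{5.1}$$

Let $Z=\eta^{-C_0}$, where $C_0$ is a large absolute constant. Apply Vaughan's identity to $\Lambda$ with both parameters equal to $Z$, and split the divisor sum for $\Lambda_R$ in the same way. This gives $f=f_0+f_1+f_2$, where:

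- $f_0$ is supported on $x\le Z(R+1)$ and is negligible;
- $f_1$ is a combination of the functions $1_I(x)1_{u\mid x}$ and $1_I(x)1_{u\mid x}\log x$ with $u\le Z^2$, so that $\|f_1\|_W\lesssim Z^2$;
- $f_2$ is $1_I$ times a sum of two Dirichlet convolutions of sequences which are $\lesssim1$ and supported on $(Z,\infty)$.

Insert this decomposition for the first factor in (5.1). If $f_1$ accounts for a third of the sum for some $h$, then $\|f_1\|_W\|\hat f\|_\infty\gtrsim T$ and we are done.

Otherwise we split $f_2$ dyadically and remove the cutoff $1_I$ by Perron's formula. After shrinking $\mathcal H$, we obtain coefficients $\alpha_u,\beta_v\lesssim1$, supported on $A<u\le2A$ and $B<v\le2B$, such that
$$\Big|\sum_{u,v}\alpha_u\beta_v\overline{f(uv+h)}e(\theta_huv)\Big|\gtrsim T\qquad(h\in\mathcal H).\tag{5.2}$$
Here $Z/2\le A\le B$ and $T\lesssim AB\le T$. In particular $A^2\le T$. None of the exponents implicit in Steps 2–4 depends on $C_0$. So we may assume that $A$ exceeds any fixed power of $1/\eta$ that we need.

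*Step 2: a relation between the frequencies.* By (5.2), the sum over $v$ is $\gtrsim B$ for many pairs $(u,h)$. Fix $u$ and a residue $h_0$ modulo $u$, and write $h=h_0+uk_1$, so that $k_1\lesssim B$. Then the functions $v\mapsto\beta_{v-k_1}e(u\theta_hv)$ correlate with the single function $v\mapsto f(uv+h_0)$ on a range $v\lesssim B$.

By (A), there are many triples $(u,h,k)$ with $0<|k|\le B$ for which $h$ and $h+uk$ lie in $\mathcal H$ and
$$\Big|\sum_v\beta_v\overline{\beta_{v+k}}\,e\big(u(\theta_{h+uk}-\theta_h)v\big)\Big|\gtrsim B .$$
Now apply (B) for each $k$. For many pairs $(h,k)$ we find a real number $\kappa$ and a set $\mathcal U$ of many $u\in(A,2A]$ such that $h+uk\in\mathcal H$ and
$$\|u\psi(u)-\kappa\|\lesssim A/T\qquad(u\in\mathcal U),\qquad\text{where }\psi(u)=\theta_{h+uk}-\theta_h.\tag{5.3}$$

*Step 3: $\psi$ is nearly constant.* Fix such a pair $(h,k)$. By (5.1), the functions $x\mapsto f(x+h+uk)e(-\theta_{h+uk}x)$, for $u\in\mathcal U$, all correlate with $f$. So (A) and (B) give the following.

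**(P)** In any subset of $\mathcal U$, many pairs $(u,u+r)$ satisfy $\psi(u+r)-\psi(u)\in\Sigma_r$. Here $\Sigma_r$ depends only on $r$, and is a union of $\lesssim1$ arcs of length $1/T$.

Comparing two pairs with the same $r$ and the same arc, we deduce:

**(Q)** If $\mathcal U'\subset\mathcal U$ contains many of the integers in an interval of length $L$, then there are $\gtrsim L^3$ quadruples $u,u+r,u+s,u+r+s$ in $\mathcal U'$ with
$$\|\psi(u)-\psi(u+r)-\psi(u+s)+\psi(u+r+s)\|\le1/T .$$

First apply (P) in blocks whose length is a large power of $1/\eta$. By the pigeonhole principle there are an integer $0\ne t\lesssim1$, a real number $\tau$, and a set $\mathcal U_1$ of many $u$, such that $u,u+t\in\mathcal U$ and $\|\psi(u+t)-\psi(u)-\tau\|\le1/T$. Subtracting (5.3) at $u$ from (5.3) at $u+t$ gives
$$t\psi(u)\equiv-(u+t)\tau+E(u)\pmod1,\qquad E(u)\lesssim A/T\qquad(u\in\mathcal U_1).\tag{5.4}$$

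Next let $L=A/K$, and apply (Q) to $\mathcal U_1$ in an interval of length $L$ in which it is dense. Take the alternating sum of (5.3) over a quadruple, and eliminate $\psi(u+r+s)$. This gives
$$\big\|s(\psi(u+r)-\psi(u))+r(\psi(u+s)-\psi(u))\big\|\lesssim A/T .$$
Multiply by $t$ and use (5.4). We find that
$$\|2rs\tau\|\lesssim LA/T\le1/K$$
for many $(r,s)\in[-L,L]^2$, with exponents independent of $K$. Take $K$ to be a large power of $1/\eta$, and apply (C) in $s$ and then in $r$. We obtain $1\le q\lesssim1$ with $\|q\tau\|\lesssim1/T$.

By (5.4), for $u\in\mathcal U_1$ the number $qt\psi(u)$ is now congruent modulo $1$ to a real number $\phi(u)\lesssim A/T$. Since $u\phi(u)\lesssim1$, we can pass to a set $\mathcal U_2$ of many $u$ on which (5.3) lifts to the real numbers. This gives a real $\kappa'$ with
$$\phi(u)-\kappa'/u\lesssim1/T\qquad(u\in\mathcal U_2).$$

Finally, apply (Q) to $\mathcal U_2$ with $L=A$, and choose a quadruple with $|r|,|s|\gtrsim A$. The alternating sum of $\phi$ is $\lesssim1/T$ modulo $1$. It is also less than $\frac12$ in absolute value, so it is $\lesssim1/T$ as a real number. The alternating sum of $1/u$ has size $\asymp|rs|/A^3\gtrsim1/A$. Therefore $\kappa'/A\lesssim1/T$, and $\|qt\psi(u)\|\lesssim1/T$ on $\mathcal U_2$. It follows that $\psi(u)$ lies in a single arc of length $1/T$ for many $u$.

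*Step 4: conclusion.* We now have $\gtrsim TBA^2$ quadruples $(h,k,u,u')$ with $u\ne u'$ and $\|\theta_{h+uk}-\theta_{h+u'k}\|\le1/T$. By the divisor bound, each pair $(h+uk,h+u'k)$ arises from $\lesssim A$ of them. So many pairs in $\mathcal H^2$ have frequencies within $1/T$ of each other.

Hence, for any fixed $C$, many of the $\theta_h$ lie within $\eta^C/T$ of a single $\theta$. For $C$ large, (5.1) then holds for these $h$ with $\theta$ in place of $\theta_h$. Squaring and summing over $h$ gives
$$\int_0^1|\hat f(\alpha-\theta)|^2|\hat f(\alpha)|^2d\alpha\gtrsim T^3 .$$
Since $\|f\|_2^2\lesssim T$, we conclude that $\|\hat f\|_\infty\gtrsim T$. ∎

## Section 6. Prime Points

We take $\vartheta=c_0/50000$ and $n_0=n_1(\vartheta)$, increased if necessary so that $n_0\ge1000$. This is an absolute constant. As in Section 4, we assume that $D(\mathbb Z)\subset\mathcal O$.

### 6.1 Counting in residue classes

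Let $\Gamma_0$ be the stabilizer of $D(\mathbb Z)$ in the group of elements of norm one. The set $V_m(\mathbb Z)$ is a finite union of $\Gamma_0$-orbits. By strong approximation, these correspond bijectively to the orbits of the closure of $\Gamma_0$ on $\prod_pV_m(\mathbb Z_p)$. The latter orbits all have the same measure for $\mu=\prod\mu_p$.

The uniform lattice point count [N-S, Theorem 3.2] applies to each orbit, and the main term is the same for all of them. So there is $\delta_1>0$ such that, for any function $\Phi$ which is bounded by $1$ and periodic modulo $q$,
$$\sum_{x\in V_m(\mathbb Z),\ \|x\|\le T}\Phi(x)=N(T)\int\Phi\,d\mu+O(q^dT^{d-n-\delta_1}).\tag{6.1}$$
Combined with the regularity of the volumes of norm balls [N-S, Proposition 3.4], the same theorem gives
$$N(T+\kappa T)-N(T-\kappa T)\ll(\kappa+T^{-\delta_1})T^{d-n}\qquad(0<\kappa<\tfrac12).\tag{6.2}$$

For squarefree $q_1,\dots,q_d$ put
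$$\Phi_{\mathbf q}(x)=\prod_j\frac{\mu(q_j)}{\varphi(q_j)}c_{q_j}(x_j).$$
This function is bounded by $1$, and $\int\Phi_{\mathbf q}\,d\mu=\prod_p\tau_p(\{j:p\mid q_j\})$, where
$$\tau_p(J)=\int\prod_{j\in J}\frac{-c_p(x_j)}{p-1}\,d\mu_p .$$
The sum of $\tau_p(J)$ over all subsets $J$ is the factor at $p$ in (1.1).

For large $p$ and $J\neq\emptyset$, the number $\pm\tau_p(J)$ is an average of values $\sigma(\xi)$ with $\xi$ of order $p$. By Lemma 3.4 it is $O(p^{-2})$. So (1.1) converges absolutely, and
$$\sum_{\mathbf q}\int\Phi_{\mathbf q}\,d\mu=\mathfrak S,\qquad\sum_{q_1\cdots q_d>Q}\Big|\int\Phi_{\mathbf q}\,d\mu\Big|\ll Q^{-1/(2d)}.\tag{6.3}$$
For the second bound we used that the least common multiple of the $q_j$ exceeds $Q^{1/d}$.

### 6.2 Completion of the proofs of Theorem 1.1 and Corollary 1.2

Choose $X\asymp T$ so that $\|x\|\le2T$ implies $|x_j|\le X$ for all $j$. Let $R_*$ be the largest power of $2$ not exceeding $X^{1/50}$. For integers $x\ne0$ write $\Lambda(|x|)=\sum_R g_R(x)$, where $R$ runs over $1,2,4,\dots,2R_*$ and
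$$g_1=1,\qquad g_R=\Lambda_R-\Lambda_{R/2}\quad(2\le R\le R_*),\qquad g_{2R_*}=\Lambda-\Lambda_{R_*}.$$
We take these functions to be even, and set $g_R(0)=0$. For every interval $I\subset[-X,X]$ we have
$$\|g_R1_I\|_\infty\ll X^\varepsilon,\qquad\|g_R1_I\|_{U^3}\ll X^\varepsilon R^{-c_0},\qquad\|g_R1_I\|_W\ll X^\varepsilon R^{25}.$$
The second bound follows from Proposition 5.1. The third follows from the definition of $\Lambda_R$ when $R\le R_*$, and from Parseval's identity when $R=2R_*$.

By Theorem 1.4 and the choice of $\vartheta$, for every coordinate box $\mathfrak B\subset[-X,X]^d$,
$$\sum_{x\in V_m(\mathbb Z)\cap\mathfrak B}\ \prod_jg_{R_j}(x_j)\ll X^{d-n+\varepsilon}(R_1\cdots R_d)^{-c_0/2000}.\tag{6.4}$$

Theorem 1.4 also handles sparse sets. Let $\Omega\subset[-X,X]$ be a set of at most $\kappa X$ integers, where $\kappa\ge1/X$. Then $\|1_\Omega\|_{U^3}\ll\kappa^{1/2}$, and so
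$$\#\{x\in V_m(\mathbb Z):\|x\|\le T,\ x_j\in\Omega\}\ll X^{d-n}\kappa^{1/2000}\|1_\Omega\|_W^\vartheta(\log X)^{d}.\tag{6.5}$$
In particular, the points with a zero coordinate number $O(X^{d-n-\delta_2})$ for some $\delta_2>0$.

*Proof of Theorem 1.1.* Expand $\prod\Lambda(|x_j|)$ into $O(\log^dX)$ products $\prod g_{R_j}(x_j)$. Let $\delta_3>0$ be small in terms of $\delta_1$, $\delta_2$ and $d$.

Consider first the products with $R_1\cdots R_d>X^{\delta_3}$. Cut the ball into cubes of side $X^{1-\delta_4}$, where $\delta_4=c_0\delta_3/(4000d)$. Use (6.4) on the cubes that lie inside the ball, and (6.2) on those that meet its boundary. The total is
$$\ll X^{d-n+\varepsilon}\big(X^{-c_0\delta_3/4000}+X^{-\delta_4}+X^{-\delta_1}\big).$$

At points with no zero coordinate, the remaining products add up to $\sum\Phi_{\mathbf q}(x)$. This sum runs over a set of tuples that all satisfy $q_1\cdots q_d\le X^{\delta_3}$. The set contains every squarefree tuple with $q_1\cdots q_d\le2^{-d}X^{\delta_3}$. By (6.1), (6.3) and the bound for points with a zero coordinate, these products contribute
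$$\mathfrak S\,N(T)+O\big(X^{d-n-\delta_3/(2d)}+X^{d-n+(d+2)\delta_3-\min(\delta_1,\delta_2)}\big).$$
This proves the first formula.

To remove the weights we apply (6.5) twice. First take $\Omega$ to be the set of proper prime powers and their negatives. Then $\kappa\ll X^{-1/2}$ and $\|1_\Omega\|_W\ll X^{1/4}$, which saves a power of $X$. Next take $\Omega$ to be the interval $|t|\le X(\log X)^{-B}$. Then $\|1_\Omega\|_W\ll\log X$, and for large $B$ this saves any desired power of $\log X$. At all other prime points the weight is $(\log T)^d(1+O(\log\log T/\log T))$. The formula for $\pi(T)$ follows. ∎

*Proof of Corollary 1.2.* Suppose a prime $p$ divides every value of $f$. Then each prime point has a coordinate equal to $\pm p$, so the prime points are not Zariski dense.

Suppose instead that $f$ is weakly primitive. Then every factor of (1.1) is positive, so $\mathfrak S>0$ and $\pi(T)\gg T^{d-n}(\log T)^{-d}$. By [N-S, Lemma 4.2], a proper subvariety of $V_m$ contains only $O(T^{d-n-\delta})$ integral points with $\|x\|\le T$, for some $\delta>0$. Hence the prime points are Zariski dense, and $r_0\le n^2$.

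Finally, if $f(x)$ has fewer than $n^2$ prime factors, then some $|x_j|\le1$. Such points lie on a proper subvariety. Hence $r_0=n^2$. ∎
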